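\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\ii}{{\rm i}}
\newcommand{\Ex}{{\mathcal E}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Ma\~n\'e's strong conjecture in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove Ma\~n\'e's strong conjecture, in the $C^\infty$ topology, for codimension one Aubry-Mather theory: given a smooth Lagrangian and a cohomology class, for an open dense set of potentials the minimizing slope is rational and carries a unique, nondegenerate periodic minimizer.
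\end{abstract}
\maketitle

\section{Introduction}

This paper is about Moser's variational problem on the torus \cite{Moser}, in which one looks for functions $u\colon\R^n\to\R$ minimizing
\[
\int L(x,u,\nabla u)\,dx
\]
under compactly supported variations. As in \cite{Moser} and \cite{BM}, the Lagrangian $L(x,u,p)$ is subject to the following conditions.
\begin{itemize}
\item (H1) : $L\in C^{l,\gamma}(\R^{2n+1})$ for some $l\ge2$ and $\gamma>0$.
\item (H2) : $L$ is $\Z^{n+1}$-periodic in $(x,u)$.
\item (H3) : $\delta I\le L_{pp}\le\delta^{-1}I$ for some $\delta>0$.
\item (H4) : $|L_{px}|+|L_{pu}|\le C(1+|p|)$ and $|L_{xx}|+|L_{xu}|+|L_{uu}|\le C(1+|p|^2)$.
\end{itemize}
The model is $L=\frac12|p|^2+V(x,u)$. We perturb $L$ by adding a \emph{potential}, that is, a function $f\in C^\infty(\T^{n+1})$.

The \emph{translates} of $u$ are the functions $u(\cdot+k)+j$ with $(k,j)\in\Z^n\times\Z$. An \emph{$(L,\rho)$-minimizer}, or minimizer of slope $\rho\in\R^n$, is a minimizer $u$ such that $u-\rho\cdot x$ is bounded and every translate of $u$ is above $u$, below $u$, or equal to $u$. For $\rho\in\Q^n$ we set $\Gamma=\{k\in\Z^n:\rho\cdot k\in\Z\}$, and we call $u$ \emph{periodic} if $u-\rho\cdot x$ is $\Gamma$-periodic. We rely on two known results.

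\begin{theorem}[\cite{Moser}]\label{moser}
There are $(L,\rho)$-minimizers for every $\rho$. If $\rho\in\Q^n$ there are periodic ones, and they are exactly the minima of $\int_{\R^n/\Gamma}L$ among the functions $u$ with $u-\rho\cdot x\in W^{1,2}(\R^n/\Gamma)$. Given $A>0$, there are $C,\gamma'>0$ such that, for $|\rho|\le A$,
\begin{itemize}
\item every $(L,\rho)$-minimizer satisfies $|u(x)-u(0)-\rho\cdot x|\le C$ and $\|\nabla u\|_{C^{1,\gamma'}}\le C$
\item any two $(L,\rho)$-minimizers $u\le v$ satisfy $|\nabla v-\nabla u|\le C(v-u)$.
\end{itemize}
\end{theorem}

The constants come from Harnack and Schauder estimates, and they can be taken the same for all the Lagrangians $L+f$ with $\|f\|_{C^2}\le1$.

\begin{theorem}[\cite{Senn91}]\label{senn}
The mean value of $L(x,u,\nabla u)$ over the ball $B(0,R)$ has a limit $\beta(\rho)$ as $R\to\infty$, which is the same for all $(L,\rho)$-minimizers $u$. The function $\beta$ is strictly convex and superlinear.
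\end{theorem}

Let $\alpha$ be the Fenchel transform of $\beta$. Given a cohomology class $c\in\R^n$, the mean action of $L-c\cdot p$ is least for the slope $\rho=\alpha'(c)$. The classes which select a given slope form the \emph{flat}
\[
D_\rho=\{c\in\R^n:\alpha'(c)=\rho\}=\partial\beta(\rho).
\]
It is compact and convex, and its support function is the one-sided derivative $v\mapsto\beta'(\rho;v)$.

Ma\~n\'e made two conjectures about periodicity of minimizers (see \cite{Massart}). The weak one \cite{Mane96} says that for a generic potential the minimizer is periodic for an open dense set of classes $c$, a set which depends on the potential. The strong one \cite{Mane97} says that a generic potential gives a periodic minimizer for a class $c$ \emph{prescribed in advance}. Bessi and Massart \cite{BM} proved the weak conjecture in codimension one. We prove the strong one, in the following form.

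\begin{definition}
We say that $L$ is \emph{locked at $c$} if
\begin{itemize}
\item $\rho=\alpha'(c)$ is rational, and $c$ is an interior point of $D_\rho$
\item up to translates, there is only one periodic $(L,\rho)$-minimizer
\item this minimizer is nondegenerate: its second variation is coercive on $W^{1,2}(\R^n/\Gamma)$.
\end{itemize}
\end{definition}

\begin{theorem}\label{main}
Let $n\ge1$ and let $L$ be a $C^\infty$ Lagrangian satisfying (H1-4).
\begin{itemize}
\item For every $c\in\R^n$, the potentials $f$ such that $L+f$ is locked at $c$ form an open and dense subset of $C^\infty(\T^{n+1})$.
\item For every countable set $Z\subset\R^n$ and a residual set of potentials $f$, the classes at which $L+f$ is locked form an open dense subset of $\R^n$ containing $Z$.
\end{itemize}
\end{theorem}

One ingredient is a quantitative form of the density theorem \cite[Proposition 2.2]{BM}, which needs no extra smoothness.

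\begin{theorem}\label{flats}
Let $L$ satisfy (H1-4) and let $A>0$. There is $C>0$ such that, for all $q\ge1$, $\rho_*\in\frac1q\Z^n$ and $\rho\in\R^n$ with $|\rho_*|,|\rho|\le A$,
\begin{itemize}
\item $0\le\beta(\rho)-\beta(\rho_*)-\beta'(\rho_*;\rho-\rho_*)\le Cq|\rho-\rho_*|^2$
\item $\dist(c,D_{\rho_*})\le Cq|\rho-\rho_*|$ for every $c\in D_\rho$.
\end{itemize}
The same $C$ works for all $L+f$ with $\|f\|_{C^2}\le1$.
\end{theorem}

For $n=1$, Theorem \ref{main} concerns time-periodic Lagrangians on the circle. It says that for a $C^\infty$ open and dense set of potentials, the Mather set of a given class is one hyperbolic periodic orbit. To our knowledge even this case is new. In the ``dimension one'' theory, the strong conjecture is known in low regularity: Figalli and Rifford \cite{FR} obtain density in the $C^1$ topology, and Contreras \cite{Contreras}, building on \cite{CFR}, proves it on surfaces in the $C^2$ topology. Massart \cite{Massart} shows that the natural method, which digs a channel along a nearby periodic orbit, fails in $C^4$. Moreover, Diophantine minimal foliations survive all small smooth perturbations \cite{Moser88}, so one cannot count on destroying them.

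Theorem \ref{flats} belongs to the line of Mather's cut and paste estimates for twist maps \cite{Mather87}, \cite{Mather90}. For $n=1$, Shi and Xue \cite{SX} obtain an exponentially small bound for the same quantity under uniform hyperbolicity. Qualitative differentiability results in codimension one are due to Senn \cite{Senn95}, Auer and Bangert \cite{AB}, and Chambolle, Goldman and Novaga \cite{CGN}.

The idea of the proof is to move the cohomology class by means of potentials. By Theorem \ref{flats}, $c$ is close to a flat of rational slope, and adding a small term $h\cdot p$ to $L$ would put $c$ in this flat. Such a term is not a potential. If a periodic minimizer leaves a wide enough gap, a potential can do the same job exactly. If this never happens, the minimizers follow a Lipschitz foliation (Section \ref{foliation}), and then a rapidly oscillating potential imitates $h\cdot p$ up to an error smaller than any prescribed power of its wavelength (Section \ref{imitation}). Brouwer's theorem absorbs the error (Section \ref{last}).

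One cannot lock all classes at once, because $\alpha'$ is onto. Unlike \cite{BM}, we need $L$ to be smooth. We do not know whether Theorem \ref{main} holds for every $L$ of class $C^{l,\gamma}$, although the model Lagrangian with $V$ of finite smoothness is covered at the end of Section \ref{last}.

\section{Every class is close to a rational flat}

\subsection{Mean values}
A \emph{competitor} of slope $\rho$ is a Lipschitz function $w$ with $w-\rho\cdot x$ bounded. We fix a free ultrafilter on $\N$ and denote by $\langle F\rangle_w$ the limit along it of the mean values of $F(x,w,\nabla w)$ over $B(0,R)$, $R\in\N$. The divergence of a bounded Lipschitz field has mean zero. So if $\psi(x,u)$ is smooth and $\psi-u$ is periodic, then
\begin{equation}\label{closed}
\langle\psi_x+\psi_u\,p\rangle_w=\rho .
\end{equation}
Comparing an $(L,\rho)$-minimizer with $w$ on $B(0,R)$ costs $O(R^{n-1})$ near the boundary. Hence
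\begin{equation}\label{lower}
\langle L\rangle_w\ge\beta(\rho),\quad\hbox{with equality if $w$ is an $(L,\rho)$-minimizer.}
\end{equation}
We write $\beta_f$ for the $\beta$-function of $L+f$. By (\ref{lower}), $|\beta_f-\beta_{f'}|\le\|f-f'\|_{C^0}$. In particular the convex functions $\beta_f$ with $\|f\|_{C^2}\le1$ are uniformly Lipschitz on bounded sets.

Given an $(L,\rho)$-minimizer $u$, set
\[
u_\theta=\inf\{u(\cdot+k)+j:\rho\cdot k+j>\theta\},\qquad\theta\in\R .
\]
These functions are $(L,\rho)$-minimizers, being monotone limits of translates of $u$ (see \cite{Moser}, \cite{Bangert}). They are nondecreasing in $\theta$, the difference $u_\theta(x)-\rho\cdot x-\theta$ is bounded, and
\begin{equation}\label{equiv}
u_\theta(\cdot+k)+j=u_{\theta+\rho\cdot k+j}.
\end{equation}
Integrating the last inequality of Theorem \ref{moser}, we get that ordered minimizers $u\le v$ satisfy
\begin{equation}\label{harnack}
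(v-u)(x)\le e^{C|x-x'|}(v-u)(x').
\end{equation}

\subsection{Proof of Theorem \ref{flats}}
\noindent{\bf First statement.} The left inequality is convexity. Let $e$ be a unit vector and $J\ge2n+5$ an integer. We shall prove that
\begin{equation}\label{goal}
qJ\Big[\beta\Big(\rho_*+\frac e{qJ}\Big)-\beta(\rho_*)\Big]\le\beta'(\rho_*;e)+\frac CJ .
\end{equation}
This is enough. If $q|\rho-\rho_*|\le1/(2n+5)$, we take for $J$ the integer part of $1/(q|\rho-\rho_*|)$ and use the monotonicity of difference quotients. Otherwise the statement follows from the Lipschitz bound on $\beta$.

Take an integer $N>J$ and set $\tau=1/(qN)$. Let $u_\theta$ be a family as above, with slope $\rho_*+\tau e$. For $s\in\Z$ put
\[
v_s=u_{\tau s},\qquad V(s)=\sum_{l=0}^{q-1}u_{\tau s+l/q}(0).
\]
Then $v_{s+qN}=v_s+1$, $V$ is nondecreasing, and $V(s+N)=V(s)+1$.

Let $M\ge1$ be the integer part of $J/(2n+5)$. Call $s$ \emph{marked} if $(V(s),V(s+1)]$ contains a multiple of $1/M$. There are at most $M$ marked integers modulo $N$. So we can choose an $N$-periodic set $E\subset\Z$, with exactly $J$ elements modulo $N$, which contains all the integers within distance $n+2$ of a marked one. We call \emph{blocks} the maximal intervals $[a,b]$ of $\Z\setminus E$. There are at most $J$ blocks modulo $N$, and each satisfies
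\begin{equation}\label{block}
V(b+n+1)-V(a-n-2)\le1/M .
\end{equation}

Define a permutation $\pi$ of $\Z$ by $\pi(s)=s+1$, except that $\pi(a-1)=b+1$ and $\pi(b)=a$ for each block. Thus $\pi$ runs through $E$ in increasing order, and permutes each block cyclically. For $s\in\Z$ define $w_s$ on the slab $i\le e\cdot x\le i+1$, $i\in\Z$, by
\[
w_s=(1-t)\,v_{\pi^i(s)-i}+t\,v_{\pi^{i+1}(s)-i-1},\qquad t=e\cdot x-i .
\]
If $s\in E$, then $\pi^i(s)-iN/J$ is bounded, so $w_s$ is a competitor of slope $\rho_*+e/(qJ)$. If $s\notin E$, then $\pi^i(s)$ is bounded, so $w_s$ is a competitor of slope $\rho_*$.

On the $i$-th slab the family $(w_s)$ is a relabelling of the family $(v_s)$, with one exception for each block: the functions $v=v_{a-1-i}$ and $v'=v_{b-i}$ are replaced by $v+t(v'-v)$ and $v'-t(v'-v)$. Let $z,z'$ be the $1$-jets of $v,v'$ at $x$. The new $1$-jets are $z+\Delta$ and $z'-\Delta$, and $|\Delta|+|z'-z|\le C(v'-v)(x)$ by Theorem \ref{moser}. Since $L$ is $C^2$,
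\[
L(z+\Delta)+L(z'-\Delta)-L(z)-L(z')\le C(v'-v)^2(x).
\]
Let $k\in\Z^n$ be a nearest lattice point to $x$, so that $|e\cdot k-i|\le n+1$. By (\ref{harnack}) and (\ref{equiv}),
\[
(v'-v)(x)\le C\big[u_{\tau(b+n+1)+\rho_*\cdot k}(0)-u_{\tau(a-n-2)+\rho_*\cdot k}(0)\big].
\]
We sum this over the $q$ blocks $[a,b]+lN$, $0\le l<q$. As $\rho_*\cdot k\in\frac1q\Z$, the brackets add up to the left side of (\ref{block}). The sum of the squares is therefore at most $C/M^2$. Summing over the blocks modulo $N$, we get at almost every $x$
\[
\sum_{s\bmod qN}L(x,w_s,\nabla w_s)\le\sum_{s\bmod qN}L(x,v_s,\nabla v_s)+\frac CJ .
\]
Taking mean values and using (\ref{lower}),
\[
qJ\,\beta\Big(\rho_*+\frac e{qJ}\Big)+q(N-J)\,\beta(\rho_*)\le qN\,\beta\Big(\rho_*+\frac e{qN}\Big)+\frac CJ .
\]
Subtracting $qN\beta(\rho_*)$ and letting $N\to\infty$ gives (\ref{goal}).

\medskip
\noindent{\bf Second statement.} Since $\beta'(\rho_*;\cdot)$ is the support function of $D_{\rho_*}$, the first statement has the following consequence. If $0<r\le1$ and
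\[
\beta(\rho_*+v)-\beta(\rho_*)\ge c\cdot v-\varepsilon\quad\hbox{whenever }|v|=r,
\]
then
\begin{equation}\label{test}
\dist(c,D_{\rho_*})\le Cqr+\varepsilon/r .
\end{equation}
Now let $c\in D_\rho$. We may assume $0<|\rho-\rho_*|\le1/2$. Let $c_*$ be the point of $D_{\rho_*}$ nearest to $c$. Then
\[
\beta(\rho_*+v)\ge\beta(\rho)+c\cdot(\rho_*+v-\rho)\ge\beta(\rho_*)+c\cdot v-|c-c_*|\,|\rho-\rho_*| .
\]
By (\ref{test}) with $r=2|\rho-\rho_*|$, we have $|c-c_*|\le2Cq|\rho-\rho_*|+\frac12|c-c_*|$.
\qed

\begin{lemma}\label{continuity}
For $\rho_*\in\Q^n$, the flat $\partial\beta_f(\rho_*)$ is continuous in $f$, for the Hausdorff distance on flats and the $C^0$ distance on $\{\|f\|_{C^2}\le1\}$.
\end{lemma}
\proof Apply (\ref{test}) to $\beta_f$ and to any $c\in\partial\beta_{f'}(\rho_*)$, with $\varepsilon=2\|f-f'\|_{C^0}$ and $r=\sqrt\varepsilon$. Then exchange $f$ and $f'$. \qed

\medskip
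We shall combine Theorem \ref{flats} with Dirichlet's theorem: for $\rho\in\R^n$ and $0<\eta\le1$, there are $q\ge1$ and $\rho_*\in\frac1q\Z^n$ with
\begin{equation}\label{dirichlet}
q\le C\eta^{-n},\qquad q|\rho-\rho_*|\le\eta .
\end{equation}

\section{If the slope stays irrational, the minimizers follow a foliation}\label{foliation}

From now on $c=0$, and $\rho(f)$ denotes the minimum point of $\beta_f$. We fix $A$ such that $|\rho(f)|\le A-1$ whenever $\|f\|_{C^2}\le1$. Throughout this section we make the following assumption, which will be refuted in Section \ref{last}.

\medskip
\noindent$(*)$ \emph{There are $m\ge2$ and $0<\varepsilon_0\le1/2$ such that $\rho(f)\notin\Q^n$ for every potential $f$ with $\|f\|_{C^m}\le2\varepsilon_0$.}

\medskip
The number $\lambda>0$ is always assumed small enough, depending only on $L$, $m$ and $\varepsilon_0$. Graphs and balls are taken in $\T^{n+1}$.

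\begin{lemma}\label{gap}
Let
\begin{itemize}
\item $f$ be a potential with $\|f\|_{C^m}\le\varepsilon_0$
\item $\rho_*\in\frac1q\Z^n$ satisfy $q|\rho(f)-\rho_*|\le\lambda^{2m+4}$
\item $u$ be a periodic $(L+f,\rho_*)$-minimizer.
\end{itemize}
Then the graph $\Sigma$ of $u$ meets every ball of radius $\lambda$.
\end{lemma}

\proof Suppose not. Then two consecutive translates of $u$ are at least $\lambda$ apart at some point, hence at least $\lambda/C$ apart over a unit cube, by (\ref{harnack}). They are uniformly Lipschitz. So, for a constant $C'$, every vertical circle contains the center of a ball of radius $4\lambda/C'$ which misses $\Sigma$. Mollifying the indicator function of $\{\dist(\cdot,\Sigma)\ge2\lambda/C'\}$ at scale $\lambda/C'$, we obtain a smooth $\phi\ge0$ which vanishes on $\Sigma$, with $\|\phi\|_{C^l}\le C_l\lambda^{-l}$ and $\int_0^1\phi(x,s)\,ds\ge\lambda/C'$ for all $x$. Set
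\[
\psi(x,u)=\int_0^u\phi(x,s)\,ds\Big/\int_0^1\phi(x,s)\,ds .
\]
Then $\psi-u$ is periodic, $\psi_u\ge0$, and $\psi_u=0$ on $\Sigma$. The $C^m$ norms of $\psi_x$ and $\psi_u$ are at most $C\lambda^{-2m-3}$.

Since $0\in\partial\beta_f(\rho(f))$, Theorem \ref{flats} gives $c_*\in\partial\beta_f(\rho_*)$ with $|c_*|\le C\lambda^{2m+4}$. Let $C_0$ be the gradient bound of Theorem \ref{moser}, and set
\[
g=-c_*\cdot\psi_x+C_0|c_*|\,\psi_u .
\]
We have $\|g\|_{C^m}\le C\lambda\le\varepsilon_0$. Let $w$ be a minimizer of $L+f+g$ with slope $\rho=\rho(f+g)$. By (\ref{closed}), $\langle g\rangle_w\ge-c_*\cdot\rho$ and $\langle g\rangle_u=-c_*\cdot\rho_*$. Therefore
\[
\min\beta_{f+g}\ge\beta_f(\rho)-c_*\cdot\rho\ge\beta_f(\rho_*)-c_*\cdot\rho_*=\langle L+f+g\rangle_u\ge\beta_{f+g}(\rho_*).
\]
So $\rho(f+g)=\rho_*$, which contradicts $(*)$. \qed

\medskip
The \emph{excess} of a competitor $w$ is $\Ex(w)=\langle L\rangle_w-\min\beta\ge0$. We set
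\[
K_0=m+n+2+n(2m+n+4).
\]

\begin{lemma}\label{mass}
If $\Ex(w)\le\lambda^{K_0}$, then $\langle{\bf 1}_B\rangle_w\ge\lambda^{K_0}$ for every ball $B$ of radius $3\lambda$.
\end{lemma}

\proof Let $B=B(z,3\lambda)$. Take a smooth $\phi$ with $0\le\phi\le{\bf 1}_B$, $\phi=1$ on $B(z,2\lambda)$ and $\|\phi\|_{C^m}\le C\lambda^{-m}$. Put $f=\lambda^{m+1}\phi$. Apply (\ref{dirichlet}) to $\rho(f)$, with $\eta=\lambda^{2m+n+4}$, and let $u$ be a periodic $(L+f,\rho_*)$-minimizer.

By Lemma \ref{gap}, the graph of $u$ meets $B(z,\lambda)$. As $\Gamma$ has index at most $q$ in $\Z^n$, this gives $\langle\phi\rangle_u\ge\lambda^n/(Cq)$. By Theorem \ref{flats}, $\beta_f$ has a subgradient of norm at most $C\eta$ at $\rho_*$. Hence
\[
\min\beta_f\ge\beta_f(\rho_*)-\frac{C\eta^2}q\ge\min\beta+\frac{\lambda^{m+n+1}/C-C\eta^2}q\ge\min\beta+2\lambda^{K_0}.
\]
Since $\langle L+f\rangle_w\ge\min\beta_f$, we get $\Ex(w)+\langle{\bf 1}_B\rangle_w\ge2\lambda^{K_0}$. \qed

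\begin{proposition}\label{follow}
There are a Lipschitz map $P\colon\T^{n+1}\to\R^n$ and a constant $C_1$ with the following property. If $u$ is an $(L+f,\rho)$-minimizer with $\|f\|_{C^2}\le1$, $|\rho|\le A$ and $\Ex(u)\le\lambda^{K_0+3}$, then
\[
|\nabla u(x)-P(x,u(x))|\le C_1\lambda\qquad\forall x\in\R^n .
\]
\end{proposition}

\proof Let $u_\theta$ be a family of minimizers of $L$ with slope $\rho(0)$. Their excess is zero, so their graphs are dense by Lemma \ref{mass}. By (\ref{equiv}), the monotone function $\theta\mapsto u_\theta(x)$ then has dense range, so it is continuous and onto. We define $P$ by $P(x,u_\theta(x))=\nabla u_\theta(x)$. It is well defined and Lipschitz by Theorem \ref{moser}.

\medskip
\noindent{\bf Observation 1.} Every competitor $w$ satisfies $\frac\delta2\langle|p-P|^2\rangle_w\le\Ex(w)$.

We use the classical calibration of Weierstrass and Hilbert. Set $b=L_p(x,u,P)$ and $a=L(x,u,P)-b\cdot P$. By (H3),
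\[
\tfrac\delta2|p-P|^2\le L-a-b\cdot p\le\tfrac1{2\delta}|p-P|^2 .
\]
At almost every point, $a_u-{\rm div}_xb=L_u-({\rm div}_xb+b_u\cdot P)$, and this vanishes by the Euler-Lagrange equation of the $u_\theta$. So $a+b\cdot p$ is given by a closed Lipschitz $n$-form on $\T^{n+1}$. After mollification such a form is cohomologous to its average. Hence $\langle a+b\cdot p\rangle_w=\bar a+\bar b\cdot\rho$ for $w$ of slope $\rho$, where the bars denote averages over $\T^{n+1}$. Taking $w=u_0$ gives $\bar a+\bar b\cdot\rho(0)=\min\beta$. It remains to show that $\bar b=0$.

Let $e$ be a unit vector and $\tau=1/N$. For $1\le l\le N$, define $w_l$ on the slab $i\le e\cdot x\le i+1$ by
\[
w_l=(1-t)u_{\tau(l+i)}+tu_{\tau(l+i+1)},\qquad t=e\cdot x-i .
\]
It has slope $\rho(0)+\tau e$, and $|\nabla w_l-P(x,w_l)|\le C(u_{\tau(l+i+1)}-u_{\tau(l+i)})$. These $N$ differences add up to $1$. By (\ref{harnack}), (\ref{equiv}) and the continuity in $\theta$, they tend to $0$ uniformly as $N\to\infty$. So for some $l$ we have $0\le\Ex(w_l)\le\tau\,\bar b\cdot e+o(\tau)$. As $e$ is arbitrary, $\bar b=0$.

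\medskip
\noindent{\bf End of the proof.} By Theorem \ref{moser}, applied to $u$ and its translates, $\nabla u$ is a uniformly Lipschitz function on the graph of $u$ in $\T^{n+1}$. Suppose that $|\nabla u-P|>C_1\lambda$ at a point $z$ of this graph. If $C_1$ is large, then $|\nabla u-P|\ge\lambda$ at all the points of the graph in $B(z,3\lambda)$. Lemma \ref{mass} and Observation 1 give $\frac\delta2\lambda^{K_0+2}\le\Ex(u)\le\lambda^{K_0+3}$, which is false for small $\lambda$. \qed

\section{Potentials can imitate closed forms}\label{imitation}

Assumption $(*)$ is not used in this section.

\begin{proposition}\label{imitate}
Let
\begin{itemize}
\item $L$ be a $C^\infty$ Lagrangian satisfying (H1-4)
\item $P\colon\T^{n+1}\to\R^n$ be Lipschitz, and $A,C_1>0$
\item $m\ge2$, $\kappa\ge2m+1$ and $K\ge2$ be integers.
\end{itemize}
Then there is $C>0$ such that, for some arbitrarily large integers $N$, there is a $C^1$ map $h\mapsto F_h$, from the ball $\{|h|\le N^{-3\kappa-2}\}$ of $\R^n$ to a finite dimensional space of potentials, with the following properties.
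\begin{itemize}
\item $\|F_h\|_{C^0}\le CN^{-\kappa}$ and $\|F_h\|_{C^m}\le C/N$.
\item If $\vartheta\in[0,1]$, and $u$ is an $(L+F_{\vartheta h},\rho)$-minimizer with $|\rho|\le A$ and $|\nabla u-P(x,u)|\le C_1/N$, then
\[
\Big|\Big\langle\frac d{d\vartheta}F_{\vartheta h}\Big\rangle_u-h\cdot\rho\Big|\le CN^{-K}.
\]
\end{itemize}
\end{proposition}

The radius of the ball does not depend on $K$, and this is essential. We shall read the Euler-Lagrange equation as a control system in the variable $x_1$, and expand it on thin layers in a Chen-Fliess series \cite{Fliess}. No Cauchy problem has to be solved, since the series is only evaluated along minimizers.

\subsection{Derivations}
Write $x=(t,y)$ with $t=x_1$. Let $H=L_{pp}(x,u,p)$, seen as a complex bilinear form, and abbreviate $H(\xi,\xi)$ to $H(\xi)$. Let $\mathcal A$ be the algebra of smooth complex functions of $x$ and of finitely many of the variables $\partial_y^\mu u$, $\partial_y^\mu u_t$, periodic in $(x,u)$. The total derivatives $D_y$ act on $\mathcal A$. The Euler-Lagrange equation of $L+g$ has the form
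\[
u_{tt}=\Phi+g_u/H_{11},
\]
with $\Phi\in\mathcal A$ independent of $g$. We define derivations of $\mathcal A$ by
\begin{gather*}
X_0=\frac\partial{\partial t}+\sum_\mu\Big(\partial_y^\mu u_t\,\frac\partial{\partial(\partial_y^\mu u)}+D_y^\mu\Phi\,\frac\partial{\partial(\partial_y^\mu u_t)}\Big),\\
X_g=\sum_\mu D_y^\mu\Big(\frac{g_u}{H_{11}}\Big)\frac\partial{\partial(\partial_y^\mu u_t)} .
\end{gather*}
Along a solution for the Lagrangian $L+\sum_jc_j(t)g_j(x,u)$, every $\ell\in\mathcal A$ satisfies
\begin{equation}\label{system}
\frac{d\ell}{dt}=X_0\ell+\sum_jc_j(t)X_{g_j}\ell .
\end{equation}

Fix $k\in\Z^n$ and put $\xi=k+p$. Let $e_1$ be the first vector of the canonical basis. Define functions $\omega_d(x,u,p)$ by $\omega_0=0$, $\omega_1=\ii/H_{11}$ and
\begin{equation}\label{recursion}
H_{11}\,\omega_{d+2}+2\ii H(\xi,e_1)\,\omega_{d+1}-H(\xi)\,\omega_d=0 .
\end{equation}
For a smooth function $\sigma(x,u,p)$, periodic in $(x,u)$, and $d\ge0$, we set
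\begin{equation}\label{Tkd}
T_{k,d}\,\sigma=\ii(\xi\cdot\sigma_p-\sigma)\,\omega_d+\sigma_{p_1}\omega_{d+1}.
\end{equation}

\begin{lemma}\label{symbol}
Let $E_l=\exp(2\pi\ii lN(k\cdot x+u))$, where $N\ge1$ is an integer. There are constants $c_0,\dots,c_{d+1}$, depending only on $d$, such that for every $a\in C^\infty(\T^{n+1},\C)$
\[
a\,T_{k,d}\,\sigma=N^{-d-1}\sum_{l=0}^{d+1}c_l\,X_{E_l}X_0^d(a\,\sigma E_{-l}).
\]
\end{lemma}

\proof Let $E=\exp(\ii\nu(k\cdot x+u))$ and $\ell=a\sigma E^{-1}$. We show that $X_EX_0^d\ell$ is a polynomial in $\nu$ of degree at most $d+1$, in which $\nu^{d+1}$ has coefficient $aT_{k,d}\sigma$. The lemma follows by taking the $(d+1)$-th finite difference with step $2\pi N$.

Fix values of all the variables, with $t=t_0$. Let $u$ be the formal power series solution of $u_{tt}=\Phi$ with these Cauchy data. Then $X_0^d\ell$ is the $d$-th derivative in $t$ of $\ell(x,u,\nabla u)$, and $X_E$ differentiates with respect to the Cauchy data. Thus
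\[
X_EX_0^d\ell=\partial_t^d(\ell_uv+\ell_p\cdot\nabla v),
\]
where $v$ is the formal solution of the linearized equation with $v=0$ and $v_t=\ii\nu E/H_{11}$ on $t=t_0$. The principal part of this equation is $\sum H_{ij}\partial_i\partial_j$. Writing $v=E(x,u(x))\,\omega$, and $\xi=k+\nabla u$, it becomes
\[
\sum H_{ij}\partial_i\partial_j\omega+2\ii\nu H(\xi,\nabla\omega)-\nu^2H(\xi)\,\omega=b_0\cdot\nabla\omega+(b_1+\nu b_2)\,\omega,
\]
with $b_0,b_1,b_2$ independent of $\nu$. We differentiate repeatedly in $t$, and note that derivatives in $y$ do not raise the degree in $\nu$. By induction, $\partial_t^d\omega$ is on $t=t_0$ a polynomial in $\nu$ of degree at most $d$, and its coefficient of degree $d$ is the $\omega_d$ of (\ref{recursion}). Finally
\[
\ell_uv+\ell_p\cdot\nabla v=\ii\nu a(\xi\cdot\sigma_p-\sigma)\,\omega+a\sigma_p\cdot\nabla\omega+(a\sigma)_u\,\omega .
\]
Applying $\partial_t^d$ and collecting the terms of degree $d+1$ gives $aT_{k,d}\sigma$. \qed

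\subsection{Proof of Proposition \ref{imitate}}
No constant below depends on $N$. Given potentials $g_1,\dots,g_J$, we write $X_j=X_{g_j}$. For a word $w=j_1\dots j_l$ in the letters $0,\dots,J$, we set $X_w=X_{j_1}\cdots X_{j_l}$ and $|w|=l$, and we denote by $\#w$ the number of nonzero letters.

\medskip
\noindent{\bf Observation 1.} There are integers $J,D\ge1$ and vectors $c_{j,w}\in\R^n$, independent of $N$, and real potentials $g_1,\dots,g_J$ with $\|g_j\|_{C^l}\le C_lN^l$ for all $l$, such that
\begin{equation}\label{ell}
\ell:=\sum_{j=1}^J\ \sum_{|w|\le D,\ \#w=2}c_{j,w}\,N^{-|w|}X_wg_j
\end{equation}
depends only on $(x,u,p)$, and $|\ell-p|\le CN^{-K}$ wherever $|p-P(x,u)|\le C_1/N$.

Indeed, by Lemma \ref{jets} the functions $T_{k,d}T_{k',d'}1$ span the $K$-jets in $p$ at each point $(x,u,p_0)$. By compactness, finitely many of them, say $\sigma_1,\sigma_2,\dots$, do so at all the points with $|p_0|\le\sup|P|+1$. A smooth right inverse of the resulting matrix gives smooth maps $a_b$, with values in $\C^n$, such that
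\[
p=\sum_ba_b(x,u,p_0)\,\sigma_b(x,u,p)+O(|p-p_0|^K)
\]
uniformly on this set. Let $P_N$ be the mollification of $P$ at scale $1/N$. Then $|P_N-P|\le C/N$ and $\|P_N\|_{C^l}\le C_lN^l$. We take for $\ell$ the real part of the sum above, with $p_0=P_N(x,u)$. Applying Lemma \ref{symbol} twice to each term, and separating real and imaginary parts, puts $\ell$ in the form (\ref{ell}).

\medskip
We now choose the scales. For a large integer $M$, let
\[
N=M^D,\qquad r=\frac1{MN},\qquad\varepsilon=N^{-\kappa},\qquad W=DK .
\]
A \emph{control} is a map $\chi=(\chi_1,\dots,\chi_J)\colon[0,1]\to\R^J$. With the convention $\chi_0=1$, its iterated integrals are defined by
\begin{equation}\label{iterated}
I_\emptyset(s)=1,\qquad I_{wj}(s)=\int_0^s\chi_jI_w .
\end{equation}
By Lemma \ref{independent} there is a smooth control $\chi^0$, compactly supported in $(0,1)$, for which the $I_w$ with $|w|<W$ are linearly independent. Choose a basis dual to them in $C_0^\infty(0,1)$, and let $Y$ be its span. Let $\mathcal U$ be a small closed ball about $\chi^0$ in $\chi^0+Y^J$. For $\chi\in\mathcal U$, the linear map
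\begin{equation}\label{invertible}
Y\ni\zeta\longmapsto\Big(\int_0^1\zeta I_w\Big)_{|w|<W}
\end{equation}
is invertible, with bounded inverse. None of these objects depends on $N$. We extend controls by periodicity and set
\[
F[\chi]=\varepsilon\sum_{j=1}^J\chi_j(t/r)\,g_j(x,u).
\]
This is a potential because $1/r$ is an integer. Since $r\ge N^{-2}$, for $\chi\in\mathcal U$ we have $\|F[\chi]\|_{C^0}\le C\varepsilon$ and $\|F[\chi]\|_{C^m}\le C\varepsilon N^{2m}\le C/N$.

\medskip
\noindent{\bf Observation 2.} If $\chi\in\mathcal U$ and $u$ is an $(L+F[\chi],\rho)$-minimizer with $|\rho|\le A$, then $|X_wg_j|\le C_wN^{|w|}$ along $u$.

To see this, pass to the variables $\tilde x=Nx$, $\tilde u=Nu$, which leave $p$ unchanged. In these variables the derivations $X_0,\dots,X_J$ are divided by $N$. The derivatives of any given order of $L$ and of the $g_j$ are bounded independently of $N$, for bounded $p$. So it is enough to bound the functions $\partial_{\tilde y}^\mu\nabla\tilde u$. By Theorem \ref{moser}, $\nabla\tilde u$ is bounded in $C^{1,\gamma'}$. The only coefficients of the rescaled equation which are not uniformly smooth are the factors $\varepsilon\chi_j(M\tilde t)$. They are bounded in $C^1$ and do not depend on $\tilde y$. Differentiating the equation in $\tilde y$ and applying the interior Schauder estimates, we get by induction that each $\partial_{\tilde y}^\mu\nabla\tilde u$ is bounded in $C^{1,\gamma'}$.

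\medskip
\noindent{\bf End of the proof.} Let $\chi$ and $u$ be as in Observation 2. Fix $y$ and $t_0\in r\Z$. For $s\in[0,1]$, let $Z_{j,w}(s)$ be the value of $r^{|w|}\varepsilon^{\#w}X_wg_j$ along $u$ at the point $(t_0+rs,y)$. By Observation 2 and (\ref{system}),
\[
|Z_{j,w}|\le C_wM^{-|w|},\qquad\frac{dZ_{j,w}}{ds}=\sum_{j'=0}^J\chi_{j'}Z_{j,j'w}.
\]
Integrating repeatedly, and using $M^{-W}=N^{-K}$, we find for $|w|<W$
\begin{equation}\label{chen}
Z_{j,w}(s)=\sum_{|w'|<W-|w|}I_{w'}(s)\,Z_{j,w'w}(0)+O(N^{-K}).
\end{equation}

Let $|h|\le N^{-3\kappa-2}$. By (\ref{ell}), $\ell=\varepsilon^{-2}\sum c_{j,w}M^{|w|}Z_{j,w}$ along $u$. So (\ref{chen}) gives
\begin{equation}\label{target}
\int_0^1h\cdot\ell\,ds=\varepsilon\sum_j\sum_{|w|<W}R_{j,w}(\chi,h)\,Z_{j,w}(0)+O(N^{-K}),
\end{equation}
where
\[
R_{j,w}(\chi,h)=\varepsilon^{-3}\sum_{w=w'w''}(h\cdot c_{j,w''})\,M^{|w''|}\int_0^1I_{w'} .
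\]
These coefficients do not depend on $u$, $y$ or $t_0$. They are smooth in $\chi$ and linear in $h$, and they are bounded by $C\varepsilon^{-3}N|h|\le C/N$.

On the other hand, for $\zeta$ in the unit ball of $Y^J$, formula (\ref{chen}) with $w=\emptyset$ gives along $u$
\begin{equation}\label{variation}
\int_0^1F[\zeta]\,ds=\varepsilon\sum_j\sum_{|w|<W}\Big(\int_0^1\zeta_jI_w\Big)Z_{j,w}(0)+O(N^{-K}).
\end{equation}
Since (\ref{invertible}) is invertible, there is a unique $\zeta=\Xi(\chi,h)\in Y^J$ with $\int_0^1\zeta_jI_w=R_{j,w}(\chi,h)$ for all $j$ and all $|w|<W$. It is smooth in $\chi$, linear in $h$, and of size $O(1/N)$. For this $\zeta$ the right sides of (\ref{target}) and (\ref{variation}) agree up to $O(N^{-K})$. Averaging over $y$ and $t_0$,
\begin{equation}\label{match}
\langle F[\Xi(\chi,h)]\rangle_u=\langle h\cdot\ell\rangle_u+O(N^{-K}).
\end{equation}
If moreover $|\nabla u-P(x,u)|\le C_1/N$, Observation 1 shows that the right side is $h\cdot\rho+O(N^{-K})$.

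For large $N$, the solution of $\dot\chi=\Xi(\chi,h)$ starting at $\chi^0$ stays in $\mathcal U$ up to time $1$. Let $\chi(h)$ be its value at time $1$, and set $F_h=F[\chi(h)]$. As $\Xi$ is linear in $h$, the value at time $\vartheta$ is $\chi(\vartheta h)$. Hence $\frac d{d\vartheta}F_{\vartheta h}=F[\Xi(\chi(\vartheta h),h)]$, and (\ref{match}) proves the proposition. \qed

\section{Proof of the main theorem}\label{last}

Replacing $L$ by $L-c\cdot p$, we may assume $c=0$.

\medskip
\noindent{\bf First step: the potentials with $\rho(f)\in\Q^n$ are dense.} Suppose they are not. After adding a potential to $L$, assumption $(*)$ holds. Let $P$ and $C_1$ be given by Proposition \ref{follow}. Apply Proposition \ref{imitate} with
\[
\kappa=K_0+4,\qquad K=(n+3)(3\kappa+2),
\]
and with $N$ large. Put $\eta=N^{-3\kappa-2}$, so that $N^{-K}=\eta^{n+3}$, and let $\rho_0=\rho(F_0)$.

Let $|h|\le\eta$ and $|\rho-\rho_0|\le2\eta$. If $u$ is an $(L+F_{\vartheta h},\rho)$-minimizer, then
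\[
\Ex(u)\le\beta_{F_0}(\rho)-\min\beta_{F_0}+CN^{-\kappa}\le C\eta+CN^{-\kappa}\le N^{-K_0-3}.
\]
By Proposition \ref{follow}, with $\lambda=1/N$, the last estimate of Proposition \ref{imitate} applies to $u$. The function $\vartheta'\mapsto\beta_{F_{\vartheta'h}}(\rho)$ is Lipschitz. By (\ref{lower}), the $C^1$ function $\vartheta'\mapsto\langle L+F_{\vartheta'h}\rangle_u$ lies above it and touches it at $\vartheta$. Its derivative at almost every $\vartheta$ is therefore $h\cdot\rho+O(\eta^{n+3})$. Integrating,
\begin{equation}\label{shift}
|\beta_{F_h}(\rho)-\beta_{F_0}(\rho)-h\cdot\rho|\le C\eta^{n+3}\qquad\hbox{for }|h|\le\eta,\ |\rho-\rho_0|\le2\eta .
\end{equation}

We apply (\ref{dirichlet}) to $\rho_0$, with a small fixed multiple of $\eta$, and then Theorem \ref{flats}. This gives $q\le C\eta^{-n}$, a slope $\rho_*\in\frac1q\Z^n$ with $|\rho_*-\rho_0|\le\eta$, and $c_*\in\partial\beta_{F_0}(\rho_*)$ with $|c_*|\le\eta/2$. By (\ref{shift}),
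\[
\beta_{F_h}(\rho_*+v)-\beta_{F_h}(\rho_*)\ge(c_*+h)\cdot v-C\eta^{n+3}\qquad\hbox{for }|v|\le\eta .
\]
Using (\ref{test}) with $r=\eta^{n+3/2}$, we get
\[
\dist\big(c_*+h,\partial\beta_{F_h}(\rho_*)\big)\le C\eta^{3/2}\le\eta/2 .
\]
Let $\pi(h)$ be the point of $\partial\beta_{F_h}(\rho_*)$ nearest to $c_*+h$. It is continuous in $h$ by Lemma \ref{continuity}, and $|h-\pi(h)|\le\eta$. By Brouwer's theorem, $h\mapsto h-\pi(h)$ has a fixed point in the ball $|h|\le\eta$. At this point $0=\pi(h)\in\partial\beta_{F_h}(\rho_*)$, that is, $\rho(F_h)=\rho_*$. Since $\|F_h\|_{C^m}\le C/N$, this contradicts $(*)$.

\medskip
\noindent{\bf Second step: the locked potentials are dense.} Let $\rho_*=\rho(f)$ be rational. We dig a channel along a periodic minimizer, as is usual in dimension one (see \cite{Massart}). Let $u$ be a periodic $(L+f,\rho_*)$-minimizer. Its graph $\Sigma$ is a smooth compact hypersurface of $\T^{n+1}$. Take a smooth $\phi\ge0$ which vanishes exactly on $\Sigma$, with $\phi_{uu}>0$ on $\Sigma$. We show that $L+f+s\phi$ is locked at $0$ for every $s>0$.

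By Theorem \ref{moser}, $u$ is still a periodic minimizer, and $\beta_{f+s\phi}(\rho_*)=\beta_f(\rho_*)$. Any periodic minimizer $v$ of slope $\rho_*$ must have $\langle\phi\rangle_v=0$, so it is a translate of $u$. The second variation at $u$ was nonnegative, and we have added to it a positive zero order term. By G\aa rding's inequality it is now coercive.

The closed form $du-\rho_*\cdot dx$ is exact on $\Sigma$, hence on a tubular neighborhood of $\Sigma$. So there is a smooth $\psi$, with $\psi-u$ periodic, such that $d\psi=\rho_*\cdot dx$ near $\Sigma$. If $w$ is an $(L+f+s\phi,\rho)$-minimizer with $|\rho-\rho_*|\le1$, then (\ref{closed}) gives
\[
|\rho-\rho_*|=|\langle\psi_x-\rho_*+\psi_up\rangle_w|\le C\langle\phi\rangle_w .
\]
Consequently
\[
\beta_{f+s\phi}(\rho)\ge\beta_f(\rho)+s\langle\phi\rangle_w\ge\beta_{f+s\phi}(\rho_*)+s|\rho-\rho_*|/C,
\]
and $0$ is an interior point of $\partial\beta_{f+s\phi}(\rho_*)$.

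\medskip
\noindent{\bf Third step: the locked potentials form an open set.} Suppose $L$ is locked at $0$, with slope $\rho_*$ and periodic minimizer $u$, and let $f_i\to0$ in $C^2$. By Lemma \ref{continuity}, $0$ is an interior point of $\partial\beta_{f_i}(\rho_*)$ for large $i$. Let $u_i$ and $u_i'$ be periodic $(L+f_i,\rho_*)$-minimizers. By Theorem \ref{moser} and the uniqueness of $u$, suitable translates of them converge to $u$ in $C^1$, and we replace them by these translates. The coefficients of the second variation of $L+f_i$, at any point of the segment $[u_i,u_i']$, converge uniformly to those of $L$ at $u$. So for large $i$ this second variation is coercive along the whole segment. As both ends are critical points, $u_i=u_i'$. Thus $L+f_i$ is locked at $0$, and the first statement of Theorem \ref{main} is proved.

\medskip
\noindent{\bf Second statement.} Enlarge $Z$ to a countable dense set, and intersect the open dense sets of potentials corresponding to the points of $Z$. A Lagrangian which is locked at $c$ is locked at every interior point of the same flat, so the set of its locked classes is open. \qed

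\medskip
The third step uses only (H1-4). Hence, if $L$ is the sum of a smooth Lagrangian and of a function $V\in C^l(\T^{n+1})$, with $3\le l<\infty$, the locked potentials are open and dense in $C^l(\T^{n+1})$. For density, approximate $V+f$ by a smooth function and apply Theorem \ref{main}.

\appendix
\section{Some control theory}

The next lemma is a form of the existence of nonsingular controls (compare \cite{Sontag}).

\begin{lemma}\label{independent}
For all $J,W\ge1$ there is a control $\chi\in C_0^\infty((0,1),\R^J)$ whose iterated integrals $I_w$, $|w|<W$, defined by (\ref{iterated}), are linearly independent functions on $[0,1]$.
\end{lemma}

\proof Let $\mathcal T$ be the free associative real algebra with unit on $\mathsf x_0,\dots,\mathsf x_J$, modulo the words of length at least $W$. For a control defined on an interval $[0,T]$, the series $S(s)=\sum_wI_w(s)\,\mathsf x_w$ solves
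\[
S'=S\Big(\mathsf x_0+\sum_{j\ge1}\chi_j\mathsf x_j\Big),\qquad S(0)=1 .
\]
The $I_w$ are independent if and only if the values of $S$ span $\mathcal T$.

Among the piecewise constant controls, on intervals of any length, choose one for which the span $\mathcal S$ of these values has the largest dimension. Prolonging the control cannot enlarge $\mathcal S$. So $S(T)\Pi\in\mathcal S$ for every finite product $\Pi$ of elements $\exp(s(\mathsf x_0+\sum a_j\mathsf x_j))$, with $s\ge0$ and $a\in\R^J$. The span of these products is a closed subalgebra of $\mathcal T$. Differentiating at $s=0$, we see that it contains all the generators, so it is $\mathcal T$. Since $S(T)$ is invertible, $\mathcal S=\mathcal T$.

Rescaling $[0,T]$ to $[0,1]$ multiplies $I_w$ by $T^{-|w|}$. Finally, independence persists under $L^1$-small changes of the control. \qed

\section{Some algebra}

We keep the notation of Section \ref{imitation}. The last step of the proof, which writes a real vector as a sum of two null vectors, is Calder\'on's device \cite{Calderon}.

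\begin{lemma}\label{jets}
Fix $(x,u,p_0)$ and $K$. The Taylor polynomials of order $K$ at $p_0$ of the functions
\[
p\longmapsto(T_{k,d}T_{k',d'}1)(x,u,p),\qquad k,k'\in\Z^n,\quad d,d'\ge0,
\]
span the complex polynomials of degree at most $K$.
\end{lemma}

\proof Suppose that a nonzero linear combination $\Lambda$ of derivatives at $p_0$ kills all these functions. Let $D$ be its order, and $\Lambda_D\ne0$ its homogeneous part of order $D$. Since the functions are polynomial in $(k,k')$, $\Lambda$ also kills them for $k,k'\in\C^n$. For $k\in\C^n$ define
\[
T_k\sigma=\frac{\sigma-(k+p)\cdot\sigma_p}{H(k+p)} .
\]
For large $s\in\C$, the recursion (\ref{recursion}) gives $\sum_d(\ii s)^{-d-1}\omega_d=-\ii/H(\xi+se_1)$. By (\ref{Tkd}),
\[
\sum_{d\ge0}(\ii s)^{-d-1}T_{k,d}\,\sigma=-T_{k+se_1}\sigma,
\]
and the series converges with any given number of derivatives in $p$, near $p_0$. So $\Lambda(T_kT_{k'}1)$ vanishes on an open set of $(k,k')\in\C^{2n}$. Being a rational function of $(k,k')$, it vanishes identically.

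Let $H_0$ be the value of $H$ at $p_0$, and let $\zeta,\zeta'\in\C^n$ satisfy $H_0(\zeta)H_0(\zeta')\ne0$. Put $k=-p_0+\varepsilon\zeta$, $k'=-p_0+\varepsilon\zeta'$ and $p=p_0+\varepsilon z$. As $\varepsilon\to0$, the function $\varepsilon^4T_kT_{k'}1$ converges smoothly, near $z=0$, to
\[
G(z)=\frac1{H_0(\zeta+z)H_0(\zeta'+z)}+\frac{2H_0(\zeta+z,\zeta'+z)}{H_0(\zeta+z)H_0(\zeta'+z)^2}.
\]
Hence $\Lambda_D$, taken at $z=0$, kills $G$.

\medskip
\noindent{\bf First case:} $n=1$. For $\zeta=\zeta'=1$, $G$ is a nonzero multiple of $(1+z)^{-4}$. None of its derivatives vanishes at $0$, a contradiction.

\medskip
\noindent{\bf Second case:} $n\ge2$. Let $\zeta_0,\zeta_0'\in\C^n$ satisfy $H_0(\zeta_0)=H_0(\zeta_0')=0$ and $b:=2H_0(\zeta_0,\zeta_0')\ne0$. Take $\zeta=\zeta_0+\varepsilon\zeta_0'/b$ and $\zeta'=\zeta_0'+\varepsilon\zeta_0/b$, so that $H_0(\zeta)=H_0(\zeta')=\varepsilon$. With $\varphi(z)=H_0(\zeta_0,z)$ and $\varphi'(z)=H_0(\zeta_0',z)$, we have near $z=0$
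\[
\varepsilon^3G(\varepsilon z)\longrightarrow b\,(1+2\varphi)^{-1}(1+2\varphi')^{-2}\qquad\hbox{as }\varepsilon\to0 .
\]
Being homogeneous, $\Lambda_D$ kills the limit, and so it kills $\sum_{j=0}^D(j+1)\varphi^{D-j}\varphi'^{\,j}$. Replacing $\zeta_0'$ by its multiples, we see that it kills each term of this sum, and therefore $(\varphi+\varphi')^D$.

Given $v\in\R^n\setminus\{0\}$, choose $v'\in\R^n$ with $H_0(v,v')=0$ and $H_0(v')=H_0(v)$. The vectors $\zeta_0=(v+\ii v')/2$ and $\zeta_0'=(v-\ii v')/2$ satisfy our conditions, and their sum is $v$. So $\Lambda_D$ kills $H_0(v,z)^D$ for all real $v$. These powers span the homogeneous polynomials of degree $D$, whence $\Lambda_D=0$, a contradiction. \qed

\end{document}
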